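# When Can Bidders Collude in a First-Price Auction by Communication Alone?

Claude

*Autonomous unpublished manuscript*

**Abstract.** First-price auctions are thought to resist bidding rings that cannot enforce their agreements. We test this view in the symmetric model with affiliated private values. The ring's mediator can only collect unverifiable reports and recommend bids. With three or more bidders, collusion is possible. For a generic distribution and any reserve price, some communication equilibrium allocates efficiently, strictly benefits every type above the reserve, and strictly lowers revenue. The same holds for a broad class of exponential-family models, including truncated normal values with any positive correlation. With two bidders, collusion is impossible: every communication equilibrium has the noncooperative winner and price.

## 1 Introduction

A bidding ring at a first-price auction faces a basic difficulty. It profits only if the winning bid falls, and a low winning bid invites another member to top it. Since Robinson (1985), this difficulty has been a leading argument for sealed bidding when collusion is a concern. Theories of collusion at first-price auctions therefore usually give the ring control over bids, side payments, or future punishments.

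This paper asks whether a ring needs any of these instruments. We use the symmetric affiliated model of Milgrom and Weber (1982), with private values. The solution concept is communication equilibrium (Myerson, 1982; Forges, 1986). Bidders report to an uninformed mediator and receive private bid recommendations. They are free to lie, to disobey, or to do both. The auction is held once, and no money passes between bidders.

Our main result is that three bidders can typically collude by communication alone (Theorem 1). For a generic distribution, there is an equilibrium in which the bidder with the highest value still wins and every type above the reserve price is strictly better off. The conclusion also holds for conditionally independent values from an exponential family with a continuum of states. The correlation may be arbitrarily weak.

The mediator gives a binary tip to the bidders whose reports fall in a narrow band. They bid more after one realization than after the other. Conditional on winning, a bidder with a higher value considers the expensive realization less likely. This weakens the link between value and payment and raises information rents. A third bidder lets the mediator construct such a tip without giving anyone a reason to misreport.

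Our second result shows that the third bidder is necessary (Theorem 2). With two bidders, communication changes neither the winner nor the price, for any distribution in the model.

**Related literature.** McAfee and McMillan (1992) study rings whose agreements are enforceable, and Hendricks, Porter and Tan (2008) extend that theory to affiliated values. Marshall and Marx (2007) show that a ring unable to control bids cannot remove all internal competition at a first-price auction. This leaves open whether it can gain anything. The closest work is Lopomo, Marx and Sun (2011). They prove that it cannot in simple environments with independent values, and give numerical evidence for some richer ones. To our knowledge, the question has remained open for affiliated values. We find that the no-gain conclusion holds for two bidders and generically fails for every larger number, even without side payments.

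Other positive results give the intermediary more to work with. It knows the values in Āzacis and Vida (2015) and, in effect, in Bergemann, Brooks and Morris (2017). It can penalize disobedience in Ortner, Sugaya and Wolitzky (2024). It uses payments and uncertainty about participation in Leyton-Brown et al. (2002). For all-pay auctions, Pavlov (2023) finds that the effect of communication depends on the reserve price and the number of bidders.

Several of our tools have precedents. Crémer and McLean (1988) use correlation to elicit information, but they rely on transfers. Goltsman and Pavlov (2014) and Dai and Merotto (2026) use mechanisms that inform only players who make a designated report. The latter separate a report's effect on rivals' actions from its effect on the reporter's information, as does our proof of Proposition 1. Our payoff comparison is a linkage argument of the kind in Milgrom and Weber (1982). Theorem 2 is proved by summing incentive constraints with suitable weights, a method used for auctions by Lopomo, Marx and Sun (2011), Bergemann, Brooks and Morris (2017), and Ahunbay and Bichler (2024).

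**Outline of the paper.** Section 2 sets out the model. Section 3 describes the mechanisms we use and their incentive constraints. Section 4 states the two theorems, and Section 5 discusses their limits. All proofs are in the appendices.

## 2 Model

### 2.1 The Auction

There are $n\ge2$ risk-neutral bidders, so each has $m=n-1$ rivals. Bidder $i$ privately knows her value $t_i\in[0,1]$. She either abstains or bids at least the reserve price $r\in[0,1)$. The highest bidder wins and pays her bid, with ties broken uniformly.

The joint density $g$ of values is symmetric, strictly positive and $C^2$ on $[0,1]^n$. It is also affiliated: $\partial_i\partial_j\log g\ge0$ for $i\ne j$. Let $\mathcal G$ be the set of such densities, with the $C^2$ topology. It is a Baire space, since it is relatively open in a closed subset of $C^2$. We write $g(t,y)$ for the density at own value $t$ and rival values $y\in[0,1]^m$.

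**Example 1 (Exponential families).** Let
$$g(t_1,\dots,t_n)=\prod_i h(t_i)\;\Psi\Big(\sum_iT(t_i)\Big),\qquad \Psi(s)=\int e^{\theta s}\,d\Lambda(\theta).$$
Here $h$ and $T$ are $C^2$, with $h>0$ and $T'>0$. The support of the positive measure $\Lambda$ has an accumulation point in $\mathbb R$, and $\Psi$ is finite on $\mathbb R$. Since $\Psi$ is log-convex, $g$ is affiliated.

This class covers values drawn independently from a one-parameter exponential family whose unknown parameter has infinite compact support. It also covers every symmetric normal distribution with positive correlation, truncated to $[0,1]^n$: take $T(t)=t$ and $\Lambda$ Gaussian.

### 2.2 Mediated Communication

A mechanism maps each profile of reports to a lottery over profiles $b$ of recommended actions. Bidder $i$ sees only $b_i$. Suppose she has value $t$, reports $q$, and takes action $\delta(b_i)$, while the others are truthful and obedient. Up to a positive factor depending on $t$, her payoff is
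$$U_i(t;q,\delta)=\int \mathbb E\big[(t-\delta(b_i))\mathbf 1\{i\text{ wins}\}\,\big|\,\text{reports }(q,y)\big]\,g(t,y)\,dy .$$
The mechanism is a *communication equilibrium* (CE) if
$$U_i(t;t,\mathrm{id})\ge U_i(t;q,\delta)\quad\text{for all } i,t,q\text{ and measurable }\delta.\tag{IC}$$

### 2.3 The Noncooperative Benchmark

Define
$$G(x|t)=\int_{[0,x]^m}g(t,y)\,dy,\qquad \lambda(x|t)=\frac{G_x(x|t)}{G(x|t)} .$$
For any function of $(x|t)$, a single argument denotes the diagonal. For example, $G(t)=G(t|t)$. Affiliation implies that $\lambda(x|t)$ is nondecreasing in $t$ (Milgrom and Weber, 1982, Lemma 1).

In the symmetric equilibrium without communication, types $t\le r$ abstain. A type $t>r$ bids $\beta(t)=t-\pi(t)$, where
$$\pi(t)=\int_r^t\exp\Big(-\int_s^t\lambda(x)\,dx\Big)ds .\tag{1}$$
Thus $\beta'=\lambda\pi$, and type $t$ earns $\pi(t)G(t)$.

**Definition 1.** A CE is *collusive above* $\omega$ if it has the benchmark allocation, gives each type $t\le\omega$ her benchmark payoff, and gives each type $t>\omega$ strictly more.

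Such an equilibrium leaves total surplus unchanged, so it strictly lowers expected revenue.

## 3 Incentive Compatibility of Band Mechanisms

Fix a band $B=(\omega,\omega']$ with $r<\omega<\omega'<1$. Let $u:[0,1]^m\to\mathbb R$ be bounded, Borel and symmetric. Assume that $u$ is unchanged when a coordinate moves within $B$. Two averages of $u$ matter:
$$k(x|t)=\frac{\int_{[0,x]^m}u(y)g(t,y)\,dy}{G(x|t)},\qquad 
\eta_q(x|t)=\frac{\int_{[0,x]^{m-1}}u(q,z)g(t,x,z)\,dz}{\int_{[0,x]^{m-1}}g(t,x,z)\,dz}.$$
Set
$$d(t)=\eta_t(t)-k(t),\qquad \chi(t)=\partial_tk(x|t)\big|_{x=t}.$$

For small $\varepsilon>0$ and $S=\pm1$, let
$$\lambda_S(x|t)=\lambda(x|t)\,\frac{1+S\varepsilon\eta_x(x|t)}{1+S\varepsilon k(x|t)} .$$
Define $\pi_S$ by (1) with $\lambda_S$ in place of $\lambda$, and put $\beta_S(t)=t-\pi_S(t)$.

The *band mechanism* works as follows. If some bidder $i$ reports in $B$, the mediator draws $S$ with probability $\frac12(1+S\varepsilon u(q_{-i}))$. This probability is the same for every such $i$. If nobody reports in $B$, she draws $S$ by a fair coin. She then tells each bidder $j$ to bid $\beta_S(q_j)$, or to abstain if $q_j\le r$.

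**Proposition 1.** *There is $\bar\varepsilon>0$, depending only on $g$, $\omega$ and a bound on $|u|$, such that the following holds for $\varepsilon\in(0,\bar\varepsilon)$. The band mechanism is a CE if*

- (B1) *$d(t)=0$ for all $t\in(r,1]\setminus B$;*
- (B2) *$\eta_q(x)\ge\eta_x(x)$ for all $x\in B$ and $q\in[0,1]$;*
- (B3) *$\beta_+>\beta_-$ on $(\omega,\omega')$, and $\beta_+(\omega')=\beta_-(\omega')$.*

*This CE is collusive above $\omega$ if, in addition,*

- (B4) *$\chi<0$ on $B$.*

By (B1) and (B3), only bidders who report in the band learn $S$, and types outside the band have no use for it. Condition (B2) deters manipulation: reporting outside the band makes a marginal rival in the band weakly more likely to bid high. Condition (B4) is the source of the gain.

## 4 Collusion through Communication

### 4.1 Possibility with Three or More Bidders

**Theorem 1.** *Let $n\ge3$ and $r\in[0,1)$.*

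1. *For each $\omega\in(r,1)$, there is an open and dense subset of $\mathcal G$ on which some CE is collusive above $\omega$.*
2. *There is a residual subset of $\mathcal G$ on which some CE is collusive above $r$, so that every type above the reserve price strictly gains.*

*These subsets contain every density in Example 1.*

To see the role of the third bidder, consider the lower edge of the band. Our construction requires $\eta_q(\omega)>k(\omega)$ for all $q<\omega$. With two bidders this cannot hold, because $\eta_q=u(q)$ and $k$ is an average of these numbers. With three, $\eta_q(\omega)$ uses beliefs conditional on two values being equal to $\omega$, whereas $k(\omega)$ conditions on one. Correlation makes these beliefs differ, so all the inequalities can hold at once.

The third bidder has a second use. The mediator lowers the probability of $S=+$ when three reports exceed $\omega$. A suitable reduction makes the two bid functions separate and then meet again at $\omega'$. They meet strictly below $\beta(\omega')$, so every higher type bids less than in the benchmark.

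### 4.2 Impossibility with Two Bidders

**Theorem 2.** *Let $n=2$, $r\in[0,1)$ and $g\in\mathcal G$. In every CE, almost surely, the object is sold if and only if $\max\{t_1,t_2\}>r$. It then goes to the bidder with the higher value, at the price $\beta(\max\{t_1,t_2\})$.*

The theorem covers all mechanisms, including asymmetric and nonmonotone ones. The proof uses two deviations. In one, a bidder understates her value and then bids the larger of her recommendation and her benchmark bid. In the other, she reports truthfully and raises low recommendations to a floor. With suitable weights, the total gain from these deviations is strictly positive if the object is misallocated with positive probability. Once the allocation is known, the price follows.

## 5 Conclusion

With affiliated private values, the first-price auction is immune to self-enforcing collusion when there are two bidders. It is generically vulnerable when there are more. An intermediary that only pools unverifiable reports and suggests bids can then harm the seller, whatever the reserve price, without ever changing the winner.

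Theorem 1 establishes existence. Our mechanism is a small perturbation of the benchmark, and we do not determine the largest attainable gain. We also do not classify the exceptional densities for $n\ge3$, or treat common values.

## Appendix A. Incentive Compatibility

Throughout the appendices, $C$ denotes a finite constant that may change between lines.

**Proof of Proposition 1.** Constants here depend only on $g$, $\omega$ and the bound on $|u|$. The $t$-derivatives of $k(x|t)$ and $\eta_q(x|t)$ are conditional covariances of $u$ with $\partial_t\log g$. They are therefore bounded by $C$.

Each $\beta_S$ is Lipschitz and strictly increasing on $[r,1]$, because $\beta_S'=\lambda_S\pi_S$, $\lambda_S(t)\le C/t$ and $\pi_S(t)\le t$. By (B1) and (B3), $\beta_+=\beta_-$ outside $(\omega,\omega')$, and both equal $\beta$ on $[r,\omega]$. All bidders use the same $S$, so the allocation is the benchmark allocation.

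Types $t\le r$ cannot earn a positive payoff. Fix $t>r$.

*Step 1: reports in the band.* Put
$$W_S(x|t)=G(x|t)(1+S\varepsilon k(x|t)),\qquad \Pi_S(x|t)=(t-\beta_S(x))W_S(x|t).$$
A bidder who reports in $B$ learns at most $S$. If she then bids $\beta_S(x_S)$, she earns $\frac12\sum_S\Pi_S(x_S|t)$. Bids above $\beta_S(1)$ are dominated.

Since $\partial_xW_S=\lambda_SW_S$, for almost every $x$ we have
$$\partial_x\Pi_S(x|t)=W_S(x|t)\Big\{(t-x)\lambda_S(x|t)+\pi_S(x)\big[\lambda_S(x|t)-\lambda_S(x|x)\big]\Big\}.$$
Write $\lambda_S=\lambda\varrho$, so that $|\varrho-1|+|\partial_t\varrho|\le C\varepsilon$. The square bracket equals
$$\lambda(x|t)\big[\varrho(x|t)-\varrho(x|x)\big]+\varrho(x|x)\big[\lambda(x|t)-\lambda(x|x)\big].$$
The first term is at most $C\varepsilon\lambda(x|t)|t-x|$ in absolute value. The second weakly has the sign of $t-x$. Hence, for small $\varepsilon$,
$$(t-x)\,\partial_x\Pi_S(x|t)\ge\tfrac12(t-x)^2G_x(x|t).$$
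So $x=t$ maximizes $\Pi_S(\cdot|t)$. A report in $B$ therefore yields at most
$$U(t):=\tfrac12\sum_S\Pi_S(t|t).$$
Since $G_x(s|t)$ is bounded away from zero for $s\ge\omega/2$, integration also gives a constant $c_0>0$ such that
$$\Pi_S(x|t)\le\Pi_S(t|t)-c_0(t-x)^2\qquad\text{for }x\ge\omega.\tag{2}$$

*Step 2: reports outside the band.* After a report $q\notin B$, the recommendation reveals nothing. Consider a bid $b\in[r,\beta_+(1)]$. We may assume $b\le t$. Let $x_S=\beta_S^{-1}(b)$. Either $x_+=x_-$, or $x_+<x_-$ and both lie in $B$.

The bid wins if the highest rival value is below $x_+$. It also wins if that value is between $x_+$ and $x_-$ and $S=-$. In the second case the highest rival reports in $B$. So $S=-$ has probability $\frac12(1-\varepsilon u(q,z))$, where $z$ lists the remaining values. The payoff is therefore
$$(t-b)\Big[G(x_+|t)+\tfrac12\int_{x_+}^{x_-}\big(1-\varepsilon\eta_q(x|t)\big)G_x(x|t)\,dx\Big].$$
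With $\eta_x$ in place of $\eta_q$, the bracket would equal $\frac12\sum_SW_S(x_S|t)$. The payoff can thus be written as
$$\tfrac12\sum_S\Pi_S(x_S|t)+\frac{\varepsilon(t-b)}2\int_{x_+}^{x_-}\big[\eta_x(x|t)-\eta_q(x|t)\big]G_x(x|t)\,dx.\tag{3}$$

If $x_+=x_-$, this is at most $U(t)$ by Step 1. Otherwise, (B2) and the derivative bound give $\eta_x(x|t)-\eta_q(x|t)\le C|t-x|$. The last term in (3) is then at most $C\varepsilon\sum_S(t-x_S)^2$. By (2), the payoff is at most $U(t)$ for small $\varepsilon$.

Truthful and obedient play yields exactly $U(t)$, by Step 1 if $t\in B$ and by (3) otherwise. This proves (IC).

*Step 3: payoffs.* Let
$$\bar\pi(t)=\frac{U(t)}{G(t)}=\tfrac12\sum_S\pi_S(t)\big(1+S\varepsilon k(t)\big).$$
This equals $\pi$ on $(r,\omega]$. On $[\omega,1]$, the function $k$ is Lipschitz, with $k'=\lambda d+\chi$ almost everywhere. Using $\pi_S'=1-\lambda_S\pi_S$, we obtain
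$$\bar\pi'=1-\lambda\bar\pi-\tfrac{\varepsilon}{2}\,\chi\,(\beta_+-\beta_-).$$
The benchmark satisfies $\pi'=1-\lambda\pi$. By (B3) and (B4), the additional term is positive on $(\omega,\omega')$ and zero afterward. Hence $\bar\pi(t)>\pi(t)$ for every $t>\omega$. ∎

## Appendix B. Three or More Bidders

Let $m\ge2$ and fix $\omega\in(r,1)$. We first show that a suitable function on $[0,\omega]^m$ extends to a collusive band mechanism. We then construct such functions.

We use a standard fact. A linear Volterra equation
$$f(t)=f_0(t)+\int_a^tK(t,s)f(s)\,ds$$
with bounded data on a bounded interval has a unique bounded solution. The solution depends continuously on $(f_0,K)$ in the supremum norm, and $|f(t)|\le C\sup_{s\le t}|f_0(s)|$.

### B.1 Extending a Base

For $x\ge\omega$, let $P(x)$ be the probability that $\max z>\omega$ when $z$ has density proportional to $g(x,x,z)$ on $[0,x]^{m-1}$. Let $Q(x)$ be the integral of $g(x,y)$ over those $y\in[0,x]^m$ with at least two coordinates above $\omega$. Put
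$$M(x)=G(x)P(x)-Q(x).$$
These functions are $C^2$ on $[\omega,1]$. We have $P(\omega)=Q(\omega)=Q'(\omega)=0$, and $P'(\omega)>0$ because $m\ge2$. Thus $M(\omega)=0<M'(\omega)$.

For a continuous symmetric $u$ on $[0,\omega]^m$, put $N(t)=\int_{[0,\omega]^m}u(y)g(t,y)\,dy$. Call $u$ a *base* if, for some $\omega_1\in(0,\omega)$:

- (T1) $d=0$ on $(0,\omega]$, and $N(\omega)=0$;
- (T2) $u(y)\ge0$ whenever $\max y\ge\omega_1$, and $\eta_q(\omega)>0$ for $q\in[0,\omega_1]$;
- (T3) $N'(\omega)<0$ and $N''(\omega)M'(\omega)>N'(\omega)M''(\omega)$.

**Lemma 1.** *If $g$ has a base, then some CE is collusive above $\omega$.*

**Proof.** *The band.* For $c\ge0$, extend $u$ to a function $u_c$ on $[0,1]^m$. Set $u_c=0$ if exactly one coordinate exceeds $\omega$, and $u_c=-c$ if at least two do. For $x>\omega$, this function has
$$\eta_x(x)=-cP(x),\qquad k(x)=\frac{N(x)-cQ(x)}{G(x)}.$$
Just above $\omega$, its value of $d$ is therefore
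$$d_c(x)=\frac{M(x)}{G(x)}\big(\gamma(x)-c\big),\qquad\text{where }\gamma=-N/M.\tag{4}$$
Both $N$ and $M$ are $C^2$ and vanish at $\omega$, so $\gamma$ extends to a $C^1$ function there. By (T3), $\gamma(\omega)>0>\gamma'(\omega)$. Also, $\chi(\omega)=N'(\omega)/G(\omega)<0$.

Choose $\omega'\in(\omega,1)$ so close to $\omega$ that:

- $M>0$ on $B$, and $\gamma$ is positive and strictly decreasing on $[\omega,\omega']$;
- for all $c\in[0,\gamma(\omega)]$, $x\in B$ and $q\le\omega_1$, the function $u_c$ has $\chi(x)<0$ and $\eta_q(x)>0$.

The second requirement can be met because both quantities differ from their values at $\omega$ by $O(x-\omega)$, uniformly in $c$ and $q$. From now on, $c\in[\gamma(\omega'),\gamma(\omega)]$.

*Above the band.* Let $a=-d_c(\omega')\ge0$. Write $y_{(1)}\ge y_{(2)}$ for the two largest coordinates of $y$. The mechanism will use
$$\hat u_c(y)=u_c(y)+a\,\mathbf 1\{y_{(1)}>\omega'\}+w(y_{(1)})\,\mathbf 1\{y_{(2)}>\omega'\},$$
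with $w$ chosen below. This function is symmetric and is unchanged by moves within $B$. It agrees with $u_c$ on $[0,\omega']^m$. So it satisfies (B4), and it satisfies (B1) for $t\le\omega$.

Let $\hat P(s|t)$ be the probability that $\max z>\omega'$ under the density proportional to $g(t,s,z)$ on $[0,s]^{m-1}$. For $t>\omega'$, condition (B1) reads
$$w(t)\hat P(t|t)=-\Big[d_c(t)+a\frac{G(\omega'|t)}{G(t)}\Big]+\int_{\omega'}^tw(s)\hat P(s|t)\frac{G_x(s|t)}{G(t)}\,ds .$$
The ratio $\hat P(s|t)/(s-\omega')$ is bounded above and away from zero. Hence this is a Volterra equation with bounded kernel for $f(s)=w(s)\hat P(s|s)$. The bracket is Lipschitz and vanishes at $\omega'$, so $|f(t)|\le C(t-\omega')$. Thus a solution $w$ exists, and $\hat u_c$ is bounded uniformly in $c$. Fix $\varepsilon$ below the corresponding $\bar\varepsilon$.

*Condition (B2).* Let $x\in B$ and $z\in[0,x]^{m-1}$.

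- If $q\le\omega_1$, then $\eta_q(x)>0\ge\eta_x(x)$.
- If $q\in(\omega_1,\omega]$, then $\hat u_c(q,z)\ge\hat u_c(x,z)$, by (T2) and the definition of $u_c$.
- If $q\in B$, then $\hat u_c(q,z)=\hat u_c(x,z)$.
- If $q>\omega'$, then $\hat u_c(q,z)=\hat u_c(x,z)+a$.

*Condition (B3).* The gap $\Delta=\beta_+-\beta_-$ vanishes at $\omega$. On $B$ it satisfies
$$\Delta'+\lambda_+\Delta=\frac{2\varepsilon\lambda\pi_-}{1-\varepsilon^2k^2}\,d_c .$$
By (4), $\Delta(\omega')$ is positive for $c=\gamma(\omega')$ and negative for $c=\gamma(\omega)$. It is continuous in $c$, so it vanishes at some intermediate $c$.

For that $c$, the function $d_c$ is first positive and then negative on $B$. Hence $\Delta(t)\exp\int_\omega^t\lambda_+$ rises strictly from zero and then falls strictly back to zero. This gives (B3), and Proposition 1 applies. ∎

### B.2 Constructing a Base

Let $I=[\omega/4,\omega/2]$. A *seed* is a continuous symmetric function $e$ on $[0,1]^m$ that vanishes outside $I^m$. Its *profile* under $g$ consists of three functions on $[0,\omega]$:
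$$\begin{aligned}
A(t)&=\int_{[0,t]^m}e(y)g(t,y)\,dy,\\
H(t)&=m\int_{[0,t]^{m-1}}e(t,z)g(t,t,z)\,dz,\\
R(q)&=m\int e(q,z)g(\omega,\omega,z)\,dz .
\end{aligned}$$
Profiles belong to the space $\mathcal X$ of triples of continuous functions such that $H$ and $R$ vanish outside $I$, while $A$ vanishes on $[0,\omega/4]$ and is $C^2$ on $[\omega/2,\omega]$. The norm on $\mathcal X$ is the sum of the three supremum norms and the $C^2[\omega/2,\omega]$ norm of $A$.

**Lemma 2.** *There is an open set $\mathcal O\subset\mathcal G\times\mathcal X$ with two properties.*

1. *If a seed has profile $(A,H,R)$ under $g$, and $(g,A,H,R)\in\mathcal O$, then $g$ has a base.*
2. *For every $g\in\mathcal G$ and $\alpha\in(0,\omega/2)$, there is $A^*\in C^2[0,\omega]$, vanishing on $[0,\omega-\alpha]$, such that $(g,A^*,0,0)\in\mathcal O$.*

**Proof.** Given $(g,A,H,R)$, let $\kappa$ and $\varphi$ be the continuous functions that vanish on $[0,\omega/4]$ and solve the Volterra equation
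$$\kappa(t)G(t)=A(t)+\int_0^t\varphi(s)G_x(s|t)\,ds,\qquad \varphi(s)=\kappa(s)-\frac{H(s)}{G_x(s|s)}.\tag{5}$$
They depend continuously on the data. Differentiating (5) shows that $\kappa$ is $C^1$ on $[\omega/2,\omega]$, and that it depends continuously on the data in that norm too.

Let $z$ have density proportional to $g(\omega,\omega,z)$ on $[0,\omega]^{m-1}$. Define
$$\begin{aligned}
\tilde\eta(q)&=\frac{R(q)}{G_x(\omega|\omega)}+\mathbb E\big[\varphi(\max\{q,\max z\})\big]-\kappa(\omega),\\
\tilde N(t)&=A(t)+\int_0^\omega\big(\varphi(s)-\kappa(\omega)\big)G_x(s|t)\,ds .
\end{aligned}$$
Let $\mathcal O$ be the set of data for which, for some $\omega_1\in(\omega/2,\omega)$,
$$\kappa'<0\text{ on }[\omega_1,\omega],\qquad \tilde\eta>0\text{ on }[0,\omega_1],\qquad \tilde N\text{ satisfies (T3)}.$$
Derivatives of $\tilde N$ at $\omega$ are taken from the left. These are strict inequalities on compact sets, so $\mathcal O$ is open.

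For part 1, put $u(y)=e(y)+\varphi(\max y)-\kappa(\omega)$. By (5), both $k(t)$ and $\eta_t(t)$ equal $\kappa(t)-\kappa(\omega)$. This gives (T1). Where $\max y\ge\omega_1$, we have $u=\kappa(\max y)-\kappa(\omega)\ge0$. Finally, $\eta_q(\omega)=\tilde\eta(q)$, and $N=\tilde N$ on $[\omega/2,\omega]$. So (T2) and (T3) hold.

For part 2, choose a smooth $\kappa$ that vanishes on $[0,\omega-\alpha]$, has $\kappa'<0$ on $(\omega-\alpha,\omega]$, and has $\kappa'(\omega)=-1$. Set
$$A^*(t)=\int_0^t\kappa'(s)G(s|t)\,ds.$$
Integration by parts shows that $\varphi=\kappa$ solves (5) for $(A^*,0,0)$. Take any $\omega_1\in(\omega-\alpha,\omega)$. Since $\kappa>\kappa(\omega)$ on $[0,\omega)$, we have $\tilde\eta>0$ on $[0,\omega_1]$.

Moreover, $\tilde N(t)=-\int_t^\omega\kappa'(s)G(s|t)\,ds$. Hence
$$\tilde N'(\omega)=-G(\omega),\qquad \tilde N''(\omega)=\kappa''(\omega)G(\omega)-(G_x+2G_t)(\omega|\omega).$$
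Choosing $\kappa''(\omega)$ large gives (T3). ∎

Let $\mathcal G_\omega$ be the set of $g\in\mathcal G$ for which some seed has $(g,A,H,R)\in\mathcal O$. The profile of a fixed seed is continuous in $g$, so $\mathcal G_\omega$ is open.

### B.3 Generic Densities

**Lemma 3.** *$\mathcal G_\omega$ is dense in $\mathcal G$.*

**Proof.** Polynomial densities with $\partial_i\partial_j\log g>0$ for all $i\ne j$ are dense in $\mathcal G$. To see this, multiply a given density by $\exp(\tau\sum_{i<j}t_it_j)$ for small $\tau>0$, approximate in $C^2$ by a polynomial, symmetrize, and normalize. Fix such a polynomial $g$. Take $A^*$ from Lemma 2 and extend it to a $C^2$ function on $[0,1]$.

Choose disjoint intervals $I_1>\dots>I_m$ inside $I$. Let $\psi_j$ be smooth, nonzero, supported in $I_j$, and orthogonal to all polynomials of degree at most $\deg g$. Let $e$ be the symmetrization of $\prod_j\psi_j(y_j)$.

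The profile of $e$ under $g$ is zero. Indeed, $A(t)$ and $H(t)$ vanish trivially unless $t$ reaches $I_1$. In the remaining cases, and always for $R$, some $\psi_j$ is integrated against a polynomial over all of $I_j$, because $m\ge2$.

Now define
$$g_\tau(t_1,\dots,t_n)=g(t_1,\dots,t_n)+\tau\sum_iA^*(t_i)\,e(t_{-i}).$$
Since $\int e=0$, we have $g_\tau\in\mathcal G$ for small $\tau>0$. The added term equals $\tau A^*(t)e(y)$ at points $(t,y)$ with $y\in I^m$. It vanishes on $I^n$ and at all points $(\omega,\omega,z)$.

The seed $e/(\tau\int e^2)$ therefore has profile exactly $(A^*,0,0)$ under $g_\tau$. As $\mathcal O$ is open, $g_\tau\in\mathcal G_\omega$ for all small $\tau>0$. ∎

### B.4 Exponential Families

**Lemma 4.** *Every density in Example 1 belongs to $\mathcal G_\omega$.*

**Proof.** In the interior of $I$, fix points $y^+>y^->\bar y_2>\dots>\bar y_{m-1}$ and an interval $I_m$ strictly below all of them. There are no points $\bar y_j$ when $m=2$. Let $\psi^\pm$ and $\psi_2,\dots,\psi_{m-1}$ be smooth probability densities supported in small neighborhoods of these points. Put $\psi_1=\psi^+-a\psi^-$, with $a>0$ chosen so that
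$$\int\Psi\Big(2T(\omega)+\sum_{j<m}T(y_j)\Big)\prod_{j<m}\psi_j(y_j)\,dy_j=0.\tag{6}$$

For a continuous $\psi_m$ supported in $I_m$, let $e$ be the average of $\prod_j\psi_j(y_j)/h(y_j)$ over all permutations of its arguments. Define
$$\Phi(s)=\int\psi_m(y)\,\Psi(s+T(y))\,dy.$$
Write $\langle\cdot\rangle$ for integration of each variable $y_j$ that appears against $\psi_j(y_j)\,dy_j$. The profile of $e$ is
$$\begin{aligned}
A(t)&=h(t)\Big\langle\mathbf 1\{y_1\le t\}\,\Phi\Big(T(t)+\sum_{j<m}T(y_j)\Big)\Big\rangle,\\
H(t)&=h(t)\psi_1(t)\Big\langle\Phi\Big(2T(t)+\sum_{1<j<m}T(y_j)\Big)\Big\rangle,\\
R(q)&=\frac{h(\omega)^2}{h(q)}\sum_{i<m}\psi_i(q)\Big\langle\Phi\Big(2T(\omega)+\sum_{j<m,\,j\ne i}T(y_j)\Big)\Big\rangle .
\end{aligned}\tag{7}$$
The term $i=m$ is absent from $R$ by (6). For fixed $\psi_1,\dots,\psi_{m-1}$, formula (7) is a bounded linear map from $\Phi\in C^2(J)$ to $\mathcal X$, where $J=[mT(0),mT(1)]$.

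*A target for $\Phi$.* Set
$$\sigma=T(y^+)+\sum_{1<j<m}T(\bar y_j),\qquad s^*=T(\omega)+\sigma,$$
$$\zeta=\min\{T(\omega)-T(y^+),\ T(y^+)-T(y^-)\}>0.$$
Choose $\alpha\in(0,\omega/2)$ with $T(\omega)-T(\omega-\alpha)<\zeta/2$, and take $A^*$ from Lemma 2. There is $\Phi^*\in C^2(\mathbb R)$, supported within $\zeta/2$ of $s^*$, such that
$$h(t)\,\Phi^*(T(t)+\sigma)=A^*(t)\quad\text{for }t\in[0,\omega].$$

Substitute $\Phi^*$ in (7) and shrink the neighborhoods. The argument of $\Phi^*$ is at least $s^*+\zeta-o(1)$ in $R$. It is at most $s^*-\zeta+o(1)$ in $H$, in the $\psi^-$ part of $A$, and in the $\psi^+$ part of $A$ when $y_1>t$.

For small neighborhoods, therefore, $H=R=0$, the $\psi^-$ part of $A$ vanishes, and the indicator in $A$ can be dropped. What remains of $A$ converges to $A^*$ in $C^2$. Fix neighborhoods so small that the image of $\Phi^*$, together with $g$, lies in $\mathcal O$.

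*Approximating the target.* It remains to show that the functions $\Phi$ obtained by varying $\psi_m$ are dense in $C^2(J)$. Suppose a continuous linear functional $L$ annihilates them all. Put $\hat L(\theta)=L(e^{\theta\,\cdot})$, an entire function of exponential type. Then
$$\int\hat L(\theta)e^{\theta s}\,d\Lambda(\theta)=0\quad\text{for }s\in T(I_m).$$
The left side is entire in $s$, because $\Psi$ is finite on $\mathbb R$. So it vanishes identically. By uniqueness of Fourier transforms, $\hat L=0$ on the support of $\Lambda$.

That support has an accumulation point, so $\hat L\equiv0$. Differentiating at zero shows that $L$ annihilates all polynomials. Hence $L=0$, and the Hahn–Banach theorem gives density. ∎

**Proof of Theorem 1.** Part 1 follows from Lemmas 1–4, with the set $\mathcal G_\omega$.

For part 2, take $\omega_j\downarrow r$. The set $\bigcap_j\mathcal G_{\omega_j}$ is residual and contains Example 1. For $g$ in this set, let the mediator use, with probability $2^{-j}$, a CE that is collusive above $\omega_j$. The constraints (IC) are linear in the mechanism, so the mixture is a CE. It has the benchmark allocation, and every type $t>r$ strictly gains. ∎

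## Appendix C. Two Bidders

**Proof of Theorem 2.** Fix a CE. Treat abstention as a bid of $-\infty$, and break ties by a random priority order drawn in advance. Let $p$ be the highest bid and $t^*=\max\{t_1,t_2,r\}$. When there is a sale, let $v$ and $v'$ be the values of the winner and the loser, and put $\xi=\beta^{-1}(\min\{p,\beta(1)\})$.

Define
$$\ell(t)=\exp\int_t^1\lambda(s)\,ds,\qquad d\nu=\lambda\ell\,dt=-d\ell .$$
Since $\lambda(t)=g(t,t)/G(t)=1/t+O(1)$, we have $\ell\le C/t$ and $d\nu\le C\,dt/t^2$. From (1),
$$\pi\,d\nu=\ell\,d\beta,\qquad d(\ell\pi)=\ell\,dt-2\pi\,d\nu.\tag{8}$$

*Step 1: preliminary bounds.* A bidder can abstain whenever she is told to bid above her value. So $p\le v$ almost surely when there is a sale.

If $r=0$, we also need to control prices near zero. Let a bidder with value above $x$ raise her bid to at least $\beta(x)$. A would-be winner loses at most $x$. A would-be nonwinner loses nothing, and gains at least $t_i-x$ when $p<\beta(x)$. Summing (IC) over bidders gives
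$$\mathbb E\big[(\min\{t_1,t_2\}-x)^+\,\mathbf 1\{p<\beta(x)\}\big]\le x .$$
Splitting on whether $\min\{t_1,t_2\}>2\sqrt x$ yields $\Pr(p<\beta(x))\le C\sqrt x$. So when $r=0$, a sale occurs almost surely and $\mathbb E\log(1/\xi)<\infty$.

*Step 2: summing constraints.* For each bidder, consider two families of deviations.

- **(D1)** Type $t>r$ reports $q<t$ and bids $\max\{b_i,\beta(t)\}$. The weight is $\dfrac{g(t,q)}{g(t,t)}\,dq\,d\nu(t)$.
- **(D2)** Type $t>r$ reports truthfully and bids $\max\{b_i,\beta(x)\}$, where $r<x<t$. The weight is $dt\,d\nu(x)$.

In (D1), the total weight on type $t$ is $\ell(t)\,dt$. Given a report profile $(t_1,t_2)$, define
$$\rho(t)=\frac{g(t,t_1)\,g(t,t_2)}{g(t,t)\,g(t_1,t_2)} .$$
We change the order of integration so that the outer variables are the reports. The total gains from (D1) and (D2) become equilibrium expectations $\mathbb E X_1$ and $\mathbb E X_2$. When there is a sale,
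$$\begin{aligned}
X_1&=\int_v^1\rho(t)\big(t-\max\{p,\beta(t)\}\big)d\nu-\ell(v)(v-p)+\int_{\max\{v',\xi\}}^1\rho\pi\,d\nu,\\
X_2&=-\int_r^v(\beta-p)^+d\nu+\int_\xi^{\max\{v',\xi\}}(v'-\beta)\,d\nu .
\end{aligned}$$
The last term in each line belongs to the loser. When there is no sale, each bidder contributes the loser's terms with $\xi=r$.

The change of order is justified as follows. Each term of $X_1$ is bounded in absolute value by $C(1+\log(1/\min\{t_1,t_2\}))$. The first term of $X_2$ is bounded in absolute value by $C\log(1/\xi)$, which is integrable by Step 1. The second is nonnegative.

By (IC), $\mathbb EX_1\le0$ and $\mathbb EX_2\le0$. Under the benchmark mechanism, every deviation in (D1) has zero gain, and $X_1$ equals
$$Y=2\int_{t^*}^1\rho\pi\,d\nu-\ell(t^*)\pi(t^*).$$
Hence $\mathbb EY=0$. The variable $Y$ depends only on the values, so this holds under our CE as well.

*Step 3: a pointwise bound.* Affiliation gives $\rho(t)\ge1$ for $t$ between $t_1$ and $t_2$, and $\rho(t)\le1$ for $t$ above both. Let $\bar\rho=1$ on $[r,t^*]$ and $\bar\rho=\rho$ on $(t^*,1]$. In $X_1$, every range of integration lies above $\min\{t_1,t_2\}$, and $\rho$ multiplies nonnegative terms. So replacing $\rho$ by $\bar\rho$ can only lower $X_1$.

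Suppose there is a sale. Writing $v'-\beta(t)=(v'-t)+\pi(t)$, we obtain
$$X_1+X_2\ge F(p)+\int_\xi^{\max\{v',\xi\}}(v'-t)\,d\nu,$$
where
$$F(p)=\int_v^1\bar\rho(t)\big(t-\max\{p,\beta(t)\}\big)d\nu-\ell(v)(v-p)-\int_r^v(\beta-p)^+d\nu+\int_\xi^1\bar\rho\,\ell\,d\beta .$$
For $p<\beta(v)$,
$$F'(p)=\ell(v)+\nu([\xi,v])-\ell(\xi)=0.$$
For almost every $p>\beta(v)$, the bound $\bar\rho\le1$ gives
$$F'(p)\ge\ell(v)-\nu([v,\xi])-\ell(\xi)=0.$$
So $F(p)\ge F(\beta(v))$. By (8), $F(\beta(v))=Y+\int_v^{t^*}\ell\,dt$. Therefore
$$X_1+X_2\ \ge\ Y+\int_v^{t^*}\ell\,dt+\int_\xi^{\max\{v',\xi\}}(v'-t)\,d\nu.\tag{9}$$

If there is no sale, we may assume $r>0$ by Step 1. Then (8) and $\pi(r)=0$ give
$$X_1+X_2\ \ge\ 2\int_r^1\bar\rho\pi\,d\nu=Y+\int_r^{t^*}\ell\,dt.\tag{10}$$

Now take expectations. Since $\mathbb E[X_1+X_2]\le0=\mathbb EY$, the nonnegative terms added to $Y$ in (9) and (10) vanish almost surely, and $\mathbb EX_1=\mathbb EX_2=0$. So the allocation is the benchmark allocation, and $\xi\ge v'$ whenever there is a sale. It follows that $X_2=-\int_r^v(\beta-p)^+d\nu$ when there is a sale, and $X_2=0$ otherwise. Hence $p\ge\beta(v)$ almost surely.

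*Step 4: the price is not higher.* Fix a bidder $i$. By Steps 1 and 3, there is a full-measure set of reports $t>r$ with the following property. Almost surely, an obedient bidder who reports $t$ wins exactly when $y<t$, and she then pays between $\beta(t)$ and $t$. For such $t$, her truthful payoff is $\pi(t)G(t)-Z(t)$, where
$$Z(t)=\int_0^t\mathbb E\big[b_i-\beta(t)\mid t,y\big]\,g(t,y)\,dy\ \in\ [0,\pi(t)G(t)].$$

Take $q<t$ in this set. Since $\log g$ is Lipschitz, reporting $q$ and obeying gives type $t$ at least
$$(t-\beta(q))G(q|t)-e^{C(t-q)}Z(q).$$
The derivative $\partial_x[(t-\beta(x))G(x|t)]$ vanishes at $t=x$ and is uniformly Lipschitz in $t$. So the first term is at least $\pi(t)G(t)-C(t-q)^2$. Condition (IC) now gives
$$Z(t)\le e^{C(t-q)}Z(q)+C(t-q)^2 .$$
Iterating along increasingly fine partitions within the set yields $Z(t)\le e^CZ(q)$. As $q\downarrow r$, we have $Z(q)\le\pi(q)G(q)\to0$. Hence $Z=0$ almost everywhere, and $p=\beta(v)$ almost surely when there is a sale. ∎
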